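# Airy universality at a crystal facet edge, without integrability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider $n$ ordered random walks above a wall on a cycle of length $L$, each penalised by $\lambda$ times the area below it. This is the terrace–ledge–kink model of a crystal near a straight facet edge. We prove that the top lines converge to the Airy line ensemble whenever $\lambda\to0$, $n\to\infty$ and $L\lambda^{2/3}\to\infty$. The steps may have any centred log-concave law, the lines may repel at short range, and no relation between $n$ and $\lambda$ is needed. We deduce the Airy limit for a volume-weighted six-vertex model with any $\Delta\le 1/2$, and for the Caputo–Ioffe–Wachtel ensemble as its tilt ratio decreases to $1$.

## 1. Introduction

A facet of an equilibrium crystal is bordered by a train of atomic ledges. The ledges cannot cross, and the volume constraint tilts each one by its area. Ferrari, Prähofer and Spohn [FPS] predicted that the outermost ledge has Airy statistics regardless of microscopic details. Aggarwal and Huang [AH, §1.1] raise this universality question for general random surfaces, and identify control of the extreme line on its fluctuation scale as the obstacle. We prove the prediction for a straight facet edge, for all models of the following class.

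### 1.1 Model and results

Let $\mathbb S$ be $\mathbb Z$ or $\mathbb R$, with counting or Lebesgue measure. A function on $\mathbb S$ is *log-concave* if its support is an interval on which its logarithm is concave. Fix:

- a log-concave probability density $p$ on $\mathbb S$ with mean $0$ and variance $\sigma^2>0$;
- nondecreasing log-concave functions $\kappa_{-1},\kappa_0,\kappa_1:\mathbb S\to[0,1]$, all equal to $1$ on some half-line $[R,\infty)$, with $\kappa_0=0$ on $(-\infty,0)$.

For loops $f,g:\mathbb Z/L\mathbb Z\to\mathbb S$, put
$$\Lambda(df)=\prod_t p\big(f(t+1)-f(t)\big)\,df(t),\qquad K(f,g)=\prod_t\prod_{d=-1}^1\kappa_d\big(f(t)-g(t+d)\big).$$
Given tilts $0<\lambda_1\le\dots\le\lambda_n$, the model is
$$\mu(dX)=\frac1Z\prod_{i=1}^n e^{-\lambda_i\sum_tX_i(t)}\,K(X_i,X_{i+1})\,\Lambda(dX_i),\qquad X_{n+1}\equiv0. \tag{1}$$
Plain non-intersecting walks correspond to $\kappa_0=\mathbf 1_{(0,\infty)}$ and $\kappa_{\pm1}=1$. We extend lines to $\mathbb R$ by periodicity and linear interpolation.

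Let $\mathcal A=(\mathcal A_i)_{i\ge1}$ be the stationary Airy line ensemble [CH]. The variable $\mathcal A_1(0)$ has the GUE Tracy–Widom law. Convergence of ensembles means weak convergence for the topology of uniform convergence on compact subsets of $\mathbb N\times\mathbb R$. Set
$$H=\Big(\frac{\sigma^2}{2\lambda}\Big)^{1/3},\qquad \tau=\Big(\frac{2}{\sigma^2\lambda^2}\Big)^{1/3}.$$

**Theorem 1.**

(a) *Take any sequence of models (1) and numbers $\lambda>0$ such that*
$$\lambda\to0,\qquad n\to\infty,\qquad L\lambda^{2/3}\to\infty,\qquad \lambda_k/\lambda\to1\ \text{ for each fixed }k. \tag{2}$$
*Then*
$$\Big(\frac{X_i(\tau t)-\mathbb EX_1(0)}{H}\Big)_{i,t}\ \Longrightarrow\ \big(\mathcal A_i(t)-\mathbb E\mathcal A_1(0)\big)_{i,t}.$$

(b) *There are $c,C>0$, depending only on $p$ and the $\kappa_d$, with the following property. For all $n\ge2$, all nondecreasing tilts with $\lambda:=\lambda_1\le c$, all $L\ge C\lambda^{-2/3}$ and all $r\geq 0$,*
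$$\mu\big(|X_1(0)-\mathbb EX_1(0)|\ge rH\big)\le Ce^{-cr}.$$

Thus, under (2), the top line has Tracy–Widom fluctuations, and all its rescaled centred moments converge. The main case is equal tilts with $n\asymp L\asymp1/\lambda$, which describes a macroscopic crystal.

The first application is to the six-vertex model, drawn as up-right lattice paths that may touch but share no edge. A vertex has weight $\mathsf a$ if it meets zero or two paths, $\mathsf b$ if a single path goes straight through it, and $\mathsf c$ if a single path turns at it. On the cylinder $\mathbb Z^2/(L,L)\mathbb Z$, take $n$ paths that each wind once and lie above a frozen diagonal staircase path. Let $X_i(t)$ be the height above the staircase of the $i$th highest path, between columns $t$ and $t+1$. Weight a configuration by the product of its vertex weights, each divided by $\mathsf a$, times the volume factor $e^{-\lambda\sum_{i,t}X_i(t)}$.

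**Corollary 2.** *If $\mathsf a,\mathsf b>0$ and $\mathsf c\ge\max(\mathsf a,\mathsf b)$, Theorem 1 holds for this model with $\sigma^2=2\mathsf b/\mathsf c$.*

These weights include square ice. They realise every value $\Delta=(\mathsf a^2+\mathsf b^2-\mathsf c^2)/(2\mathsf a\mathsf b)\le1/2$.

The second application is to the ensemble $\mu_{a,b}$ of Caputo, Ioffe and Wachtel [CIW]. It consists of infinitely many ordered Brownian lines above a wall, with area tilts $ab^{i-1}$, where $b>1$.

**Corollary 3.** *Fix $a>0$ and let $Y\sim\mu_{a,b}$. As $b\downarrow1$,*
$$\Big((2a)^{1/3}\big[Y_i\big((2/a^2)^{1/3}t\big)-\mathbb EY_1(0)\big]\Big)_{i,t}\Longrightarrow\big(\mathcal A_i(t)-\mathbb E\mathcal A_1(0)\big)_{i,t}.$$

### 1.2 Previous results

**General steps.** Ioffe, Velenik and Wachtel [IVW] proved that a *fixed* number $n$ of equally tilted walks converges, as $\lambda\to0$, to a determinantal diffusion. Letting $n\to\infty$ *afterwards*, Ferrari and Shlosman [FSh] obtained the Airy$_2$ process, and Dimitrov and Serio [DS] obtained the Airy line ensemble. For walks without tilt, Denisov, FitzGerald and Wachtel [DFW] proved an Airy limit when the number of walks grows more slowly than the power $3/50$ of the number of steps.

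**Macroscopically many lines.** Here Airy limits are known for integrable models. Examples are plane partitions (Ferrari and Spohn [FSp]) and lozenge tilings of polygons (Aggarwal and Huang [AH2]). Recent work treats alternating sign matrices (Liao [L]) and the domain-wall six-vertex model [DW]. Dimitrov, Sarieddine, Yang and Zhou [DSYZ] analyse a determinantal area-tilted model on a cylinder with $L\asymp\lambda^{-2/3}$. They prove tightness from exact formulas, noting that the area tilt obstructs the usual Gibbsian argument.

**Geometric tilts.** Hegde, Kim and Serio [HKS] proved convergence to $\mu_{a,b}$ for a growing number of log-concave walks. Their estimates, like the tail and mixing estimates of [CG, GW], concern $b$ bounded away from $1$, where the lines stay within $O(H)$ of the wall.

Theorem 1 removes the order of limits in [IVW, FSh, DS] and puts no upper bound on $n$. To my knowledge it is the first Airy limit for a macroscopic number of walks with a general step law. It does not address curved facet edges or the three-dimensional Ising model.

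### 1.3 Method

We build on the key idea of [HKS]. Stochastic monotonicity reduces the ensemble, one line at a time, to a single walk above a deterministic floor. A lower bound on the partition function then forces that walk to drop to the floor (their *dropping lemma*).

In [HKS] this recursion starts at the wall and loses about $\lambda_i^{-1/3}$ at line $i$. For equal tilts these losses are not summable. We instead put the floor at the unknown *median of the top line*. By the FKG inequality, keeping all lines below this level costs only a constant factor per time interval of length $\tau$, whatever $n$ is. The dropping argument can afford this cost, and it gives tightness uniformly in $n$ (Sections 3 and 4).

The characterisation theorem of [AH] then identifies every limit up to a random vertical shift. In Section 5 we show that the shift is constant by inserting one extra line. The use of an extra path as a probe is reminiscent of the tangent method [CS] and of [DW].

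## 2. Preliminaries

### 2.1 Monotonicity

We use the FKG and Holley–Preston inequalities in the form given in [KR, §2]. Let $w,w'\ge0$ be functions on a finite power of $\mathbb S$, with finite nonzero integrals, such that
$$w(x)w'(y)\le w(x\wedge y)\,w'(x\vee y).$$
Then the law with density proportional to $w$ is stochastically dominated ($\preceq$) by the law with density proportional to $w'$. If $w=w'$, this law is positively associated.

The displayed inequality with $w=w'$ holds for every function of one variable. It also holds for every log-concave function of the difference of two variables, and it is stable under products. This gives two properties of (1).

**(FKG)** Increasing events are positively correlated under $\mu$, and so are decreasing events.

**(Mon)** Freeze any set of the variables $X_i(t)$. The conditional law of the others increases stochastically if we raise the frozen values or lower the tilts. It also increases if we delete a *ceiling* or insert a *floor*. Here a ceiling is a nonincreasing factor depending on one free variable, and a floor is a nondecreasing one.

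Let $\mu^{(k)}$ be the model with $n-k$ lines and tilts $\lambda_{k+1},\dots,\lambda_n$. If $X\sim\mu$ and $X^-\sim\mu^{(1)}$, then
$$(X_2,\dots,X_n)\ \preceq\ (X^-_1,\dots,X^-_{n-1})\ \preceq\ (X_1,\dots,X_{n-1}). \tag{3}$$
For the first relation, freeze $X_1$ and delete the ceiling it imposes. For the second, freeze $X_n$, lower it to $0$, and raise each tilt $\lambda_i$ to $\lambda_{i+1}$. By iteration, the top line of $\mu^{(k)}$ is dominated by $X_1$.

### 2.2 Scaling

Put
$$N=\lceil\tau\rceil,\quad h=\frac1{\lambda N},\quad \theta_i=\frac{\lambda_i}{\lambda},\quad \ell=\frac LN,\quad J=\lfloor\ell\rfloor.$$
As $\lambda\to0$ we have $N/\tau\to1$, $h/H\to1$ and $\sigma^2N/h^2\to2$. So we may use $(N,h)$ in place of $(\tau,H)$.

Let $m$ be a median of $\max_{0\le t\le N}X_1(t)$. Define
$$\hat f(t)=\frac{f(Nt)-m}{h},\qquad x_i=\hat X_i,\qquad M_i=\max_{[0,1]}x_i.$$
Thus $0$ is a median of $M_1$.

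Up to a constant factor, the tilt of line $i$ equals $\exp(-\theta_i\int_0^\ell x_i)$. From now on we use this normalisation for $Z$ and for the partition function $Z^{(k)}$ of $\mu^{(k)}$.

Cut the circle $[0,\ell]$ into the blocks $I_j=[j-1,j]$ for $1\le j<J$, and $I_J=[J-1,\ell]$. Let $O_j(f)$ be the oscillation of $\hat f$ on $I_j$.

### 2.3 Random walk estimates

Let $S$ be the walk with step density $p$, and let $p_j$ be the density of $S_j$. Log-concavity implies that $p$ is bounded and has exponential tails. If $\mathbb S=\mathbb Z$, its support contains $\{-1,0,1\}$. The following standard facts therefore hold as $\lambda\to0$, for fixed $A$ and $T\geq 1$.

**(W1)** The local central limit theorem holds, and $\sup p_j\le C/\sqrt j$.

**(W2)** $\mathbb E\exp(A\max_{j\le TN}|S_j|/h)\le C_{A,T}$, by Doob's inequality.

**(W3)** The same bound holds uniformly for bridges with between $N/T$ and $TN$ steps and displacement at most $Th$ in absolute value. If the rescaled length and endpoints converge, the rescaled bridge converges to a Brownian bridge of variance $2$ per unit time.

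To see (W3), note that by (W1) the first two thirds of the bridge have a bounded density with respect to the free walk. This density converges uniformly to its Brownian counterpart. The same holds for the reversed bridge, so (W2) and Donsker's theorem apply.

Constants below may depend on $p$, the $\kappa_d$, and fixed parameters such as $k$ and $A$. They never depend on $n$, $L$ or $\lambda$.

For a measurable set $\Gamma$ of $k$-tuples of paths on $\{0,\dots,N\}$, let $q(\Gamma)$ be the supremum, over starting points, of the probability that $k$ independent walks lie in $\Gamma$. For loops $f_1,\dots,f_k$, let $V_\Gamma$ be the number of $j<J$ such that their restriction to $[(j-1)N,jN]$, translated in time, lies in $\Gamma$.

**Lemma 4.** *Fix $k\geq 1$ and $A\geq 0$. For small $\lambda$, all $J\ge2$ and all $y\in\mathbb R$:*

(a) $\Lambda(y\le\hat f\le y+1\text{ everywhere})\ge e^{-CJ}$.

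(b) *If $0<q\le1$ and $q(\Gamma)\le q$, then*
$$\int\exp\Big(-\frac14\sum_{i\le k}|\hat f_i(0)-y|+A\sum_{i\le k}\sum_{j\le J}O_j(f_i)\Big)\,q^{-V_\Gamma/2}\,d\Lambda^{\otimes k}\le e^{CJ}.$$
*The constant does not depend on $y$, $q$ or $\Gamma$.*

*Proof.* (a) Restrict each of $\hat f(0),\dots,\hat f(J-1)$ to $[y+\frac13,y+\frac23]$. Each corresponding value of $f$ then ranges over a set of measure at least $h/4$. Given these values, the paths across one block that stay in the tube have mass at least $c/h$, by (W1) and (W3). The total mass is at least $(c/4)^J$.

(b) First integrate one loop over the interior of its last block, with the endpoints fixed. If $O',O''$ are the oscillations on the two halves of this block, then $e^{AO_J}\le e^{2AO'}+e^{2AO''}$. In each term, integrating the unweighted half gives at most $C/h$ by (W1). Integrating the other half then gives at most $C$ by (W2). So the last block contributes at most $(C/h)^k$, uniformly in the endpoints.

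On the remaining blocks the paths are now free walks. By Cauchy–Schwarz and (W2), each block contributes at most
$$\big(\mathbb Ee^{2A\sum_iO_j(f_i)}\big)^{1/2}\big(1+q(\Gamma)/q\big)^{1/2}\le C,$$
uniformly in its starting points. Finally, the integral over the values $f_i(0)$ is at most $(Ch)^k$. ∎

The next lemma describes local limits. Let $f_1,\dots,f_k$ be independent walk bridges on an integer interval whose rescaling tends to $[\alpha,\beta]$, where $\alpha<\beta$. Suppose their rescaled endpoints converge, and let $B_1,\dots,B_k$ be the limiting Brownian bridges. Let $f_{k+1}$ be a deterministic path whose rescaling converges uniformly to a continuous function $B_{k+1}$.

Let $w_N$ be $\exp(-\sum_{i\le k}\theta_i\int\hat f_i)$ times those factors of $\prod_{i\le k}K(f_i,f_{i+1})$ that involve an interior value of one of the bridges.

**Lemma 5.** *Suppose that, for each $i\le k$, $\theta_i\to1$ and $B_i\ne B_{i+1}$ at both $\alpha$ and $\beta$. Then for bounded continuous $F$,*
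$$\mathbb E[F(\hat f)\,w_N]\to\mathbb E\Big[F(B)\,e^{-\sum_{i\le k}\int B_i};\ B_1>\dots>B_{k+1}\text{ on }[\alpha,\beta]\Big].$$

*Proof.* Couple the bridges so that they converge uniformly almost surely.

Almost surely $\min(B_i-B_{i+1})\ne0$ for each $i$. Indeed, write $B_i=\xi\varphi+B_i'$, where $\varphi$ is a tent function positive on $(\alpha,\beta)$ and $\xi$ is a Gaussian variable independent of everything else. At most one value of $\xi$ makes the minimum zero.

If all these minima are positive, every $\kappa$ factor eventually equals $1$, because $R/h\to0$ and $1/N\to0$. If one minimum is negative, some $\kappa_0$ factor eventually vanishes. Uniform integrability follows from (W3). ∎

By the Cameron–Martin formula:

**(CM)** Weighting a Brownian bridge of variance $2$ on $[\alpha,\beta]$ by $e^{-\int B}$ has the effect of adding $(t-\alpha)(t-\beta)$ to it.

### 2.4 Facts about the Airy line ensemble

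A strictly ordered ensemble has the *Brownian Gibbs property* if finitely many consecutive lines on a compact interval, given everything else, are independent standard Brownian bridges conditioned to preserve the order. We use three known results.

**(A1)** (Aggarwal–Huang [AH].) Let $(\mathcal L_i)_{i\ge1}$ have the Brownian Gibbs property on $\mathbb R$. Suppose that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$\mathbb P\big(|\mathcal L_1(t)+2^{-1/2}t^2|\le\varepsilon t^2+C_\varepsilon\big)\ge1-\varepsilon\quad\text{for all }t.$$
Then $\mathcal L$ has the law of $2^{-1/2}(\mathcal A_i(t)-t^2+\zeta' t+\zeta)$, for some random pair $(\zeta',\zeta)$ independent of $\mathcal A$.

**(A2)** (Soshnikov [So]; see [AH, §1.2].) With $\gamma_k=(3\pi k/2)^{2/3}$, we have $\mathcal A_k(0)+\gamma_k\to0$ in probability as $k\to\infty$. Note that $\gamma_{k+1}-\gamma_k\to0$.

**(A3)** (See [RRV].) $\mathbb P(\mathcal A_1(0)\le-r)\le Ce^{-cr^3}$ for $r\ge0$.

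## 3. Dropping to the median

In this section $k$ is fixed. We assume only that $\lambda$ is small, $J\ge5$, $n>k$, and $\theta_i\in[\frac12,2]$ for $i\le k$. Define
$$\pi_i(y)=\mu(x_i\le y\text{ everywhere}).$$
The circle is covered by $J+1$ unit intervals. Hence (FKG) and rotation invariance give
$$\pi_i(y)\ge\mu(M_i\le y)^{J+1},\qquad\text{in particular}\quad\pi_1(0)\ge2^{-J-1}. \tag{4}$$

We compare $Z$ with $Z^{(k)}$ in two ways. Since $K\le1$, every event $E$ depending on the top $k$ lines satisfies
$$Z\,\mu(E)\le Z^{(k)}\int_E e^{-\sum_{i\le k}\theta_i\int\hat f_i}\,d\Lambda^{\otimes k}. \tag{5}$$

In the other direction, (3) shows that under $\mu^{(k)}$ all rescaled lines are at most $y$ with probability at least $\pi_1(y)$. Above such a configuration, insert $k$ lines in the tubes
$$[y+1,y+2],\ [y+3,y+4],\ \dots,\ [y+2k-1,y+2k].$$
Since $h\ge R$, all the new interaction factors equal $1$. Lemma 4(a) gives
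$$Z\,\mu(x_k\ge y\text{ everywhere})\ge Z^{(k)}\,\pi_1(y)\exp\Big(-y\ell\sum_{i\le k}\theta_i-CJ\Big). \tag{6}$$

**Lemma 6 (dropping).** *For all $y\in\mathbb R$ and $r\ge0$,*
$$\pi_1(y)\,\mu(M_1\ge y+r)^{J-1}\le e^{CJ-(J-1)r/4}.$$

*Proof.* Consider the increasing events
$$G=\{x_1\ge y\text{ everywhere}\},\qquad U=\{\max_{I_j}x_1\ge y+r\text{ for all }j<J\}.$$
By (FKG),
$$\mu(M_1\ge y+r)^{J-1}\le\mu(U)\le\frac{\mu(U\cap G)}{\mu(G)}.$$
Apply (5) to the numerator and (6) to the denominator, both with $k=1$. Writing $g=\hat f-y$, we get
$$\pi_1(y)\,\mu(M_1\ge y+r)^{J-1}\le e^{CJ}\int_{U\cap G}e^{-\theta_1\int g}\,d\Lambda.$$
On $U\cap G$ we have $g\ge0$, and
$$\int g\ \ge\ \sum_{j<J}\Big(\max_{I_j}g-O_j\Big)\ \ge\ \frac{g(0)}2+\frac{(J-1)r}2-\sum_jO_j.$$
Now use $\theta_1\ge\frac12$ and Lemma 4(b) with $q=1$. ∎

The next lemma is the recursive step of [HKS], with flat ceilings.

**Lemma 7.** *For $i<k$ and all $y$, we have $\pi_i(y+2)\ge e^{-CJ}\pi_{i+1}(y)$.*

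*Proof.* Freeze all lines except line $i$, and suppose $x_{i+1}\le y$ everywhere. Delete the ceiling imposed by line $i-1$, if there is one. Insert the floor $x_i\ge y+1$, which makes the interaction with line $i+1$ equal to $1$. By (Mon), line $i$ is dominated by the normalisation of the measure
$$\mathbf 1_{\{g\ge0\}}\,e^{-\theta_i\int g}\,\Lambda(df),\qquad g=\hat f-y-1.$$
For $g\geq 0$ we have $\theta_i\int g\ge\frac12(g(0)-O_1)$. So the total mass is at most $e^{CJ}$, by Lemma 4(b). The mass of $\{g\le1\}$ is at least $e^{-CJ}$, by Lemma 4(a). Hence $x_i\le y+2$ everywhere with conditional probability at least $e^{-2CJ}$. ∎

**Proposition 8.** *For $i\le k$ and $r\ge0$,*
$$\mu(|M_i|\ge r)\le Ce^{-r/8},\qquad \mu(|x_1(0)|\ge r)\le Ce^{-r/16}.$$

*Proof.* Lemma 6 with $y=0$, together with (4), gives $\mu(M_1\ge r)\le Ce^{-r/4}$. This bounds all the upper tails.

Lemma 6 with $y=-r$, together with $\mu(M_1\ge0)\ge\frac12$, gives $\pi_1(-r)\le e^{CJ-(J-1)r/4}$. For $r\ge2k$, Lemma 7 and (4) then give
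$$\mu(M_i\le-r)^{J+1}\le\pi_i(-r)\le e^{CJ}\pi_1(-r+2k)\le e^{C'J-(J-1)r/4}.$$
Taking $(J+1)$th roots proves the first bound.

It remains to bound the lower tail of $x_1(0)$. Let $t_-$ be the first integer $t\in[-2N,-N]$ with $X_1(t)\ge m-rh$, and let $t_+$ be the last such integer in $[N,2N]$. By the first bound, both exist outside an event of probability $Ce^{-r/8}$.

The event that $(t_-,t_+)$ takes a given value does not depend on $X_1$ strictly between these two times. We may therefore condition on it and freeze all other variables. Lower $X_1(t_-)$ and $X_1(t_+)$ to their minimum $u$, and delete the floor imposed by $X_2$.

By (Mon), $X_1$ dominates on this interval a bridge $u+hg$ from $u$ to $u$, reweighted by a factor between $e^{-8\|g\|_\infty}$ and $e^{8\|g\|_\infty}$. By (W3), the reweighted probability that $\|g\|_\infty\ge r$ is at most
$$e^{-r}\,\frac{\mathbb Ee^{9\|g\|_\infty}}{\mathbb Ee^{-8\|g\|_\infty}}\le Ce^{-r}.$$
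Hence $\mu(x_1(0)\le-2r)\le Ce^{-r/8}$. ∎

In particular $|\mathbb Ex_1(0)|\le C$. The case $k=1$, $\lambda=\lambda_1$ proves **Theorem 1(b)**.

We next show that events which are rare for free walks are rare for the top lines. The proof is a form of the standard specific-entropy argument.

**Proposition 9.** *If $0<q<1$ and $q(\Gamma)\le q$, then*
$$\mu\big((X_1,\dots,X_k)|_{[0,N]}\in\Gamma\big)\le\frac{C}{\log(1/q)}.$$

*Proof.* Combine (4), (5) and (6) with $y=0$. They show that the law of the top $k$ lines has density at most
$$\exp\Big(CJ+2\sum_{i\le k}\int|x_i|\Big)$$
with respect to $\Lambda^{\otimes k}$.

For $j\le J$, let $M_{ij}=\max_{[j-1,j]}x_i$. On $I_j$ we have $|x_i|\le|M_{ij}|+O_j(X_i)$. Therefore
$$\sum_{i\le k}\Big(\frac14|x_i(0)|+2\int|x_i|\Big)\le5\sum_{i,j}\big(|M_{ij}|+O_j(X_i)\big).$$
Lemma 4(b) with $A=5$ now gives
$$\mathbb E\Big[q^{-V_\Gamma/2}\,e^{-5\sum_{i,j}|M_{ij}|}\Big]\le e^{CJ}.$$
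By Jensen's inequality, rotation invariance and Proposition 8,
$$\tfrac12\log(1/q)\,\mathbb EV_\Gamma\le CJ+5J\sum_{i\le k}\mathbb E|M_i|\le C'J.$$
Finally, $\mathbb EV_\Gamma$ is $J-1$ times the probability to be bounded. ∎

## 4. Limits are Airy up to a shift

From now on assume (2).

**Proposition 10.** *The ensembles $(x_i)$ are tight. Every subsequential limit has the law of $(\mathcal A_i+\zeta)_{i\ge1}$, for some real random variable $\zeta$ independent of $\mathcal A$.*

*Proof.* **Tightness.** Let $\Gamma$ be the event that one of $k$ rescaled paths varies by more than $\varepsilon$ on some subinterval of $[0,1]$ of length $\delta$. By Donsker's theorem, $\limsup q(\Gamma)\to0$ as $\delta\to0$. Proposition 9 therefore controls the modulus of continuity of $x_1,\dots,x_k$ on $[0,1]$. Proposition 8 controls their maxima. Rotation invariance then gives tightness on every compact interval.

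Let $\mathcal X$ be a subsequential limit. It is weakly ordered. It is also stationary, because $x$ is invariant under shifts by multiples of $1/N$.

**No contact at a fixed time.** Take $\Gamma=\{|f_i(N)-f_{i+1}(N)|<\varepsilon h\}$. By (W1), $q(\Gamma)\le C(\varepsilon+1/h)$. Apply Proposition 9, pass to the limit, and let $\varepsilon\to0$. This gives $\mathcal X_i(1)>\mathcal X_{i+1}(1)$ almost surely. By stationarity the same holds at every fixed time.

**Gibbs property.** Fix $k$ and $\alpha<\beta$. Freeze everything except the top $k$ lines strictly between times $\lceil\alpha N\rceil$ and $\lfloor\beta N\rfloor$. Their conditional law is that of independent bridges reweighted by the factor $w_N$ of Lemma 5.

Let $F$ be a bounded continuous function of finitely many values of the top $k$ lines in $(\alpha,\beta)$. Let $G$ be a bounded continuous function of finitely many other values. Then
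$$\mathbb E[F(x)G(x)]=\mathbb E\Big[\frac{\mathbb E_{\rm br}[Fw_N]}{\mathbb E_{\rm br}[w_N]}\,G(x)\Big],$$
where $\mathbb E_{\rm br}$ averages over bridges with the frozen boundary data.

Use Skorokhod's representation so that $x\to\mathcal X$ almost surely. The limiting boundary values are strictly ordered. So Lemma 5 applies to the numerator and denominator, and the limit of the denominator is positive.

By bounded convergence, the top $k$ lines of $\mathcal X$ on $[\alpha,\beta]$ have the following conditional law. They are Brownian bridges of variance $2$, weighted by $e^{-\sum\int B_i}$, and conditioned to stay strictly ordered above $\mathcal X_{k+1}$. Further conditioning gives the corresponding statement for any consecutive set of lines. By (CM), the ensemble $\mathcal L_i(t)=2^{-1/2}(\mathcal X_i(t)-t^2)$ has the Brownian Gibbs property.

**Identification.** Since $\mathcal X_1$ is stationary, (A1) applies. Thus $\mathcal X$ has the law of $\mathcal A_i(t)+\zeta't+\zeta$. Both $\mathcal X_1(t)/t$ and $\mathcal A_1(t)/t$ tend to $0$ in probability as $t\to\infty$, so $\zeta'=0$. ∎

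## 5. The shift is deterministic

A random shift is compatible with the Gibbs property of the limit. To exclude it we return to the finite system. The idea is that an extra line pressing on the ensemble for a long time would strongly favour low values of $\zeta$. But (3) shows that adding a line does not change the law of $\zeta$.

**Proposition 11.** *In Proposition 10, $\zeta$ is almost surely constant.*

*Proof.* Work along a subsequence on which $x\Rightarrow\mathcal A+\zeta$.

**Step 1: deleting a line does not change the shift.** Let $X^-\sim\mu^{(1)}$, and let $x^-$ be its rescaling with the same $m,h,N$. The models $\mu^{(1)}$ also satisfy (2). By (3) and Proposition 8, their medians differ from $m$ by $O(h)$.

Proposition 10 therefore gives $x^-\Rightarrow\mathcal A+\zeta^-$ along a further subsequence, with $\zeta^-$ independent of $\mathcal A$. By (3),
$$\mathcal A_{k+1}(0)+\zeta\ \preceq\ \mathcal A_k(0)+\zeta^-\ \preceq\ \mathcal A_k(0)+\zeta.$$
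Add $\gamma_k$ and let $k\to\infty$. By (A2), $\zeta^-$ has the same law as $\zeta$. So $x^-\Rightarrow\mathcal A+\zeta$ as well.

**Step 2: restoring the line on a finite interval.** Fix an integer $T\ge1$ and a real number $v$. Let $u_N$ be the least point of $\mathbb S$ that is at least $m+vh$.

Under $\mu$, freeze $X_1$ outside $(-TN,TN)$, and suppose $x_1(-T),x_1(T)<v$. Raise $X_1(\pm TN)$ to $u_N$. Delete the factors $\kappa_d(X_1(t)-X_2(t+d))$ at all frozen times $t$; these are ceilings for $X_2$. By (Mon), the conditional law increases.

In the resulting law, the marginal of the lower $n-1$ lines is $\mu^{(1)}$ reweighted by
$$W_N(X_1^-)=\mathbb E_{\rm br}[w_N].$$
Here $w_N$ is the weight of Lemma 5 for a single bridge from $u_N$ to $u_N$ on $[-TN,TN]$, with $f_2=X_1^-$. This law does not depend on the frozen values. Hence, for all $k$ and $z$,
$$\mu\big(x_{k+1}(0)>z,\ x_1(\pm T)<v\big)\;\mathbb E[W_N]\ \le\ \mathbb E\big[W_N;\ x_k^-(0)>z\big]. \tag{7}$$

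By (W3), $W_N$ is bounded by a constant depending on $T$ and $v$. The variables $\mathcal A_1(\pm T)+\zeta$ have no atoms, so they almost surely differ from $v$. Lemma 5 and Skorokhod's representation show that $(x^-,W_N)\Rightarrow(\mathcal A+\zeta,W)$, where
$$W=\mathbb E_B\Big[e^{-\int_{-T}^T(B+v)};\ B+v>\mathcal A_1+\zeta\text{ on }[-T,T]\Big].$$
Here $B$ is an independent Brownian bridge of variance $2$ from $0$ to $0$ on $[-T,T]$.

Define the nondecreasing function
$$Q_T(u)=\mathbb P\big(B(t)+t^2-T^2+u>\mathcal A_1(t)\text{ for all }|t|\le T\big).$$
By (CM) and the independence of $\zeta$ and $\mathcal A$,
$$\mathbb E[W\mid\zeta]=c_{T,v}\,Q_T(v-\zeta)$$
for a constant $c_{T,v}>0$.

Fix $s\in\mathbb R$ and take $z=s-\gamma_k$ in (7). Pass to the limit along the subsequence using the portmanteau theorem, and then let $k\to\infty$ using (A2). We obtain
$$\Big(\mathbb P(\zeta>s)-2\,\mathbb P(\mathcal A_1(0)+\zeta\ge v)\Big)\,\mathbb E\,Q_T(v-\zeta)\ \le\ \mathbb E\big[Q_T(v-\zeta);\,\zeta\ge s\big]\ \le\ Q_T(v-s). \tag{8}$$

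**Step 3: a contradiction.** Suppose $\zeta$ is not constant. Then there are $s\in\mathbb R$ and $\delta,\eta>0$ with
$$\mathbb P(\zeta>s)\ge2\eta,\qquad\mathbb P(\zeta\le s-\delta)\ge\eta.$$
The first factor in (8) does not depend on $T$, and it is at least $\eta$ for all large $v$. The second factor is at least $\eta\,Q_T(v-s+\delta)$. So there is $u_0$ such that
$$Q_T(u+\delta)\le\eta^{-2}Q_T(u)\qquad\text{for all }u\ge u_0\text{ and all }T.$$
Iterating $O(T^2)$ times gives, for large $T$,
$$Q_T(2T^2)\le e^{CT^2}Q_T(u_0), \tag{9}$$
with $C$ independent of $T$.

The left side of (9) tends to $1$ as $T\to\infty$. Indeed, $\min B>-T^2/2$ with probability tending to $1$. Also, Proposition 8 and a union bound give
$$\mathbb P\Big(\max_{[-T,T]}\mathcal A_1+\zeta>T^2/4\Big)\le CTe^{-T^2/32}.$$
So $\max_{[-T,T]}\mathcal A_1<T^2/2$ with probability tending to $1$.

For the right side, look only at time $0$. The variable $B(0)$ is centred Gaussian with variance $T$. By (A3),
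$$Q_T(u_0)\le\mathbb P\big(B(0)>T^2/2-u_0\big)+\mathbb P\big(\mathcal A_1(0)<-T^2/2\big)\le Ce^{-cT^3}.$$
So the right side of (9) tends to $0$, a contradiction. ∎

**Proof of Theorem 1(a).** By Propositions 10 and 11, every subsequence has a further subsequence along which $x\Rightarrow\mathcal A+\zeta$ with $\zeta$ constant. By Proposition 8, $x_1(0)$ is uniformly integrable, so $\mathbb Ex_1(0)\to\mathbb E\mathcal A_1(0)+\zeta$. Therefore
$$x-\mathbb Ex_1(0)\Longrightarrow\mathcal A-\mathbb E\mathcal A_1(0).$$
This limit does not depend on the subsequence, so the whole sequence converges. ∎

## 6. Proofs of the corollaries

**Proof of Corollary 2.** Place the staircase at height $t$ between columns $t$ and $t+1$. In column $t+1$, path $i$ climbs
$$j=X_i(t+1)-X_i(t)+1\ge0$$
edges. Ignoring contacts, its vertices in this column have total weight $\mathsf b/\mathsf a$ if $j=0$, and $(\mathsf c/\mathsf a)^2(\mathsf b/\mathsf a)^{j-1}$ if $j\ge1$.

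The climbs of each path sum to $L$. So multiplying these weights by a geometric factor in $j$ does not change the law, and we may take
$$p(-1)\propto1,\qquad p(j-1)\propto(\mathsf c/\mathsf b)^2\rho^{\,j}\quad(j\ge1),\qquad\rho=\frac{\mathsf b}{\mathsf b+\mathsf c}.$$
Summing geometric series gives $\mathbb Ej=1$ and $\mathbb Ej^2=1+2\mathsf b/\mathsf c$. Thus $p$ has mean $0$ and variance $2\mathsf b/\mathsf c$. It is log-concave because $\mathsf c\ge\mathsf b$.

Consecutive paths are ordered and share no edge exactly when, for all $t$,
$$X_i(t)-X_{i+1}(t)\ge1\quad\text{and}\quad X_i(t)-X_{i+1}(t+1)\ge1.$$
Equality in the second condition means that the two paths turn at a common vertex. That vertex has weight $1$ instead of $(\mathsf c/\mathsf a)^2$.

So the model is (1) with $\kappa_{-1}=1$, $\kappa_0=\mathbf 1_{[1,\infty)}$ and
$$\kappa_1(u)=\begin{cases}0,&u\le0,\\(\mathsf a/\mathsf c)^2,&u=1,\\1,&u\ge2.\end{cases}$$
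The function $\kappa_1$ is nondecreasing and log-concave because $\mathsf c\ge\mathsf a$. ∎

**Proof of Corollary 3.** In (1), take $p$ standard Gaussian, $\kappa_0=\mathbf 1_{(0,\infty)}$ and $\kappa_{\pm1}=1$. Set $\lambda_i=ab^{i-1}\varepsilon^{3/2}$ and $L=T/\varepsilon$, with $T$ and $1/\varepsilon$ integers. Let
$$Y^{\varepsilon,T,n}_i(t)=\varepsilon^{1/2}X_i(t/\varepsilon).$$
We recover $\mu_{a,b}$ by three successive weak limits.

1. As $\varepsilon\to0$, this ensemble converges to $n$ ordered area-tilted Brownian loops of length $T$ above the wall. Indeed, the rescaled measure $\Lambda$ is the Brownian loop measure sampled on a grid. The weights converge almost everywhere. They are dominated by the integrable function $\prod_i\exp(-aT(|Y_i(0)|-\operatorname{osc}Y_i))$.

2. The killed Feynman–Kac semigroup of these $n$ lines has symmetric, strictly positive Hilbert–Schmidt kernels, so its top eigenvalue is simple and isolated. As $T\to\infty$, the periodic law therefore converges to the stationary ground-state diffusion. This diffusion is also the infinite-time limit of the $n$-line ensemble with zero boundary conditions [DLZ].

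3. As $n\to\infty$, these stationary ensembles converge to $\mu_{a,b}$. This is the construction of $\mu_{a,b}$ in [CIW].

Theorem 1(b) gives exponential concentration of $Y_1^{\varepsilon,T,n}(0)$ about its mean, uniformly for small $\varepsilon$, large $T$ and $n\ge2$. Hence the means also converge in each of the three limits.

Now let $b\downarrow1$ along any sequence. For each $b$, choose $n$, $T$ and $1/\varepsilon$ larger than $1/(b-1)$, such that the laws of $Y^{\varepsilon,T,n}-\mathbb EY_1^{\varepsilon,T,n}(0)$ and $Y-\mathbb EY_1(0)$ are within Prokhorov distance $b-1$.

These discrete models satisfy (2) with $\lambda=a\varepsilon^{3/2}$. Moreover $\varepsilon^{1/2}H=(2a)^{-1/3}$ and $\varepsilon\tau=(2/a^2)^{1/3}$. Theorem 1(a) gives the claim. ∎
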